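\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}

\title{\bf Minimal models of Hamiltonian torus actions\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a weak factorization theorem in symplectic geometry. Any two free symplectic quotients of a connected Hamiltonian torus manifold with proper momentum map are joined by deformations and by blowups and blowdowns along smooth symplectic submanifolds. Guillemin and Sternberg proved this in 1989 for quasi-free actions; for general actions the known factorization passes through orbifolds. We give two applications. First, we classify compact Hamiltonian torus manifolds of any dimension and complexity up to equivariant blowups, blowdowns and deformations: the classes of complexity $d$ correspond bijectively to the birational classes of symplectic $2d$-manifolds. In particular, the compact semitoric manifolds of each dimension lie in a single class. Second, we show that a compact symplectic manifold is rational if it has a Hamiltonian circle action with an isolated minimum. No K\"ahler structure is assumed.
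\end{abstract}

\section{Introduction}

The convexity theorem of Atiyah~\cite{At} and Guillemin--Sternberg~\cite{GS82} attaches a polytope to every compact connected symplectic $2n$-manifold $M$ with an effective Hamiltonian action of a torus $T$. The number $d=n-\dim T$ is the \emph{complexity} of the action. When $d=0$ the manifold is called toric, and Delzant~\cite{De} showed that the polytope determines it. The semitoric manifolds of Pelayo and V\~u Ng\d{o}c~\cite{PV}, and their analogues in higher dimensions, carry actions of complexity one.

In dimension four these manifolds are organized by blowups. Each is obtained by blowing up a member of a short list of minimal models. The list is due to Oda~\cite{Oda} for toric manifolds, to Karshon~\cite{Ka} for circle actions, and to Kane, Palmer and Pelayo~\cite{KPP} for semitoric manifolds; see also~\cite{LFP}.

In~\cite{KPP} the case $2n\geq6$ was set aside as out of reach, even for toric manifolds. Pelayo and Santos~\cite{PS} later constructed toric $6$-manifolds with arbitrarily many fixed points and no toric blowdown, and concluded that no such list should be expected. The remedy suggested by algebraic geometry is to allow blowups as well as blowdowns, and to look for one model in each equivalence class.

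\begin{definition}
Two compact symplectic manifolds are \emph{birational} if they are joined by a finite sequence of symplectic blowups, blowdowns and deformations. A manifold birational to $\CP^n$ is \emph{rational}.
\end{definition}

This relation goes back to Guillemin and Sternberg~\cite{GS89}, and it underlies the symplectic birational geometry of Hu, Li and Ruan~\cite{HLR}. All manifolds and all centers in the sequence are smooth. The basic source of birational pairs is the following.

\begin{theorem}[Guillemin--Sternberg 1989]\label{thm_GS}
Suppose that a Hamiltonian circle action on a compact connected symplectic manifold is free away from its fixed points. Then its nonempty regular symplectic quotients are birational to one another.
\end{theorem}

Most actions violate this hypothesis. When finite stabilizers occur, the intermediate quotients are orbifolds and they change by weighted blowups~\cite{Go}. For projective varieties the passage from weighted blowups to smooth ones is the hard part of the weak factorization theorem. That theorem was proved by Morelli~\cite{Mo} and W\l odarczyk~\cite{W97} in the toric case, and by Abramovich, Karu, Matsuki and W\l odarczyk~\cite{AKMW,W03} in general. It cannot be applied to Hamiltonian actions, because already in dimension six these need not admit an invariant K\"ahler structure~\cite{To}; see also~\cite{CKT}.

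\medskip
\noindent{\bf Main Question.} \emph{What are the inequivalent models of compact Hamiltonian torus manifolds under equivariant blowups, blowdowns and deformations?}
\medskip

We remove the hypothesis on stabilizers between the two levels in Theorem~\ref{thm_GS}, for tori of any dimension (Theorem~\ref{thm_fact}), and we use this to answer the question.

\medskip
\noindent{\bf Main Theorem.} \emph{Every compact connected Hamiltonian $T$-manifold of dimension $2n$ and complexity $d$ is equivariantly birational to $Q\times\CP^{n-d}$, where $T$ acts trivially on the symplectic $2d$-manifold $Q$. The birational class of $Q$ is a complete invariant, and it can be read from one fixed component, as in Theorem~\ref{thm_models}.}
\medskip

Thus in complexity one the only invariant is the genus. Every compact semitoric manifold, of any dimension, is equivariantly birational to $\CP^n$. So is every compact Hamiltonian torus manifold with isolated fixed points, K\"ahler or not.

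Here is the idea of the proof. To each point at which the topology of the quotient changes we attach a list of integers, which records the orders of the nearby finite stabilizers. The aim is to make all entries $0$ or $\pm1$ without changing the two given quotients. We use a single operation: choose an element $g$ of the torus, and cut along its fixed set with the rotation angles of $g$ as weights. Each cut enlarges the torus by one circle, so the ambient space remains a manifold. The effect on the lists is given by a linear formula, and the problem becomes combinatorial.

The combinatorial argument is an adaptation of Morelli's $\pi$-desingularization~\cite{Mo,AMR}, in the form given to it by W\l odarczyk~\cite{W03,W09}. The subdivisions of Lemma~\ref{lem_elem} and the division into classes in Proposition~\ref{prop_reduce} are modeled on theirs. Cutting with rotation angles as weights was used by Niederkr\"uger and Pasquotto~\cite{NP} to resolve a single symplectic quotient, and enlarging the torus is in the spirit of Delzant's construction. The new ingredient is Proposition~\ref{prop_mod}, which realizes every step of the combinatorial algorithm on an arbitrary Hamiltonian manifold. It needs no holomorphic coordinates, no invariant divisors, and no compatibility between the choices made at different steps.

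\subsubsection*{Structure of the article}
Section~\ref{sec_main} states the results and Section~\ref{sec_back} recalls the standard constructions we use. Section~\ref{sec_lists} introduces the lists and the cutting operation, and Section~\ref{sec_standard} solves the combinatorial problem. We prove the factorization theorem in Section~\ref{sec_walls} and the classification in Section~\ref{sec_models}. Section~\ref{sec_ex} contains examples, and Section~\ref{sec_cor} proves the corollaries.

\section{Main results}\label{sec_main}

Throughout, $G$ is a compact Lie group, possibly trivial, and momentum maps are equivariant. A \emph{$G$-manifold} is a compact symplectic manifold without boundary with a Hamiltonian $G$-action.

\begin{definition}
We write $X\sim_G X'$ for the equivalence relation on $G$-manifolds generated by:
\begin{enumerate}
\item equivariant symplectomorphisms;
\item deformations, that is, smooth paths of invariant symplectic forms for which the action is Hamiltonian;
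\item equivariant blowups along compact invariant symplectic submanifolds.
\end{enumerate}
When $G$ is trivial we write $X\sim X'$.
\end{definition}

\begin{theorem}[Symplectic weak factorization]\label{thm_fact}
Let $K$ be a torus, and let $W$ be a connected symplectic manifold with a Hamiltonian action of $K\times G$. Suppose that the momentum map $\Phi\colon W\to\kk^*$ of $K$ is proper. If $\alpha,\beta\in\Phi(W)$ and $K$ acts freely on $\Phi^{-1}(\alpha)$ and on $\Phi^{-1}(\beta)$, then
\[
\Phi^{-1}(\alpha)/K\ \sim_G\ \Phi^{-1}(\beta)/K.
\]
\end{theorem}

Now let $T$ be a torus of positive dimension, and fix $\xi_0\in\mathfrak t$ generating a dense one-parameter subgroup. Let $M$ be a connected $T$-manifold of dimension $2n$ with an effective action of complexity $d$. The $\xi_0$-component of the momentum map attains its minimum on a connected component $F$ of $M^T$. If $\dim F=2e$ then $e\leq d$, because $T$ acts faithfully on the normal spaces of $F$. Put
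\[
Q(M)=F\times\CP^{d-e}.
\]

\begin{theorem}[Minimal models]\label{thm_models}
Let $M$ and $M'$ be connected $T$-manifolds of dimension $2n$ with effective actions of complexity $d$.
\begin{enumerate}
\item[(a)] $M\sim_T Q(M)\times\CP^{n-d}$, where $T$ acts trivially on the first factor and by a standard toric action on the second.
\item[(b)] $M\sim_T M'$ if and only if $Q(M)\sim Q(M')$.
\end{enumerate}
Hence $Q\mapsto Q\times\CP^{n-d}$ induces a bijection from the birational classes of compact connected symplectic $2d$-manifolds to the classes of such $M$ under $\sim_T$. The birational class of $Q(M)$ does not depend on $\xi_0$.
\end{theorem}

The first consequence is a symplectic counterpart of a theorem of Bia\l ynicki-Birula~\cite{BB} on algebraic $\C^*$-actions.

\begin{cor}\label{cor_rational}
Let $M$ be a compact connected symplectic $2n$-manifold with a nontrivial Hamiltonian circle action, and let $F$ be the minimum set of the Hamiltonian, with $\dim F=2e$. Then $M\sim F\times\CP^{n-e}$. In particular, $M$ is rational if $F$ is a point, and so whenever the fixed points are isolated.
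\end{cor}

A \emph{compact semitoric manifold} of dimension $2n\geq4$ is a compact connected integrable system $(M,\om,(\Phi,H))$ in which $\Phi$ is the momentum map of an effective action of an $(n-1)$-torus $T$, and all singular points are non-degenerate without hyperbolic blocks.

\begin{cor}\label{cor_semitoric}
Every connected $T$-manifold of dimension $2n\geq4$ and complexity one is equivariantly birational to $\Sigma_g\times\CP^{n-1}$ for exactly one $g\geq0$, where $\Sigma_g$ is the surface of genus $g$. Every compact semitoric manifold is $T$-equivariantly birational to $\CP^n$ with a linear action.
\end{cor}

Fine and Panov~\cite{FP} conjectured that a compact symplectic $6$-manifold with $c_1=[\om]$ and a nontrivial Hamiltonian circle action is diffeomorphic to a complex Fano threefold. We obtain a birational form of this statement.

\begin{cor}\label{cor_fano}
Every compact connected symplectic $6$-manifold with $c_1=[\om]$ and a nontrivial Hamiltonian circle action is rational.
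\end{cor}

\begin{remark}
In these results blowups and blowdowns occur in any order. We do not prove that all blowups can be made first. For toric varieties that is Oda's strong factorization conjecture, recently proved in complex dimension three~\cite{O3}. In Corollary~\ref{cor_semitoric} the steps respect the $T$-action, but we do not claim that they respect the last integral $H$.
\end{remark}

\section{Background: cuts, blowups and projective bundles}\label{sec_back}

We take $S^1=\R/\Z$. On $\C$ the function $\pi|z|^2$ generates $z\mapsto e^{2\pi\mathrm it}z$. On $T^*S^1=S^1\times\R$, with coordinates $(\theta,s)$, the function $s$ generates the translations of $\theta$. A general reference for this section is~\cite{MS}. All auxiliary choices are made invariant under the compact groups present.

\subsection{Local normal form and convexity}
Let a torus $K$ act on $W$ with momentum map $\Phi$. Let $x$ have stabilizer $\Ga$, with Lie algebra $\mathfrak h$. The \emph{slice} at $x$ is the unitary $\Ga$-representation $V=T_x(Kx)^\om/T_x(Kx)$. Choose a splitting $\kk^*=\mathfrak h^\circ\oplus\mathfrak h^*$, where $\mathfrak h^\circ$ is the annihilator of $\mathfrak h$. By~\cite{GS84}, a neighborhood of the orbit $Kx$ is isomorphic to a neighborhood of the zero section in
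\begin{equation}\label{eq_model}
K\times_\Ga(\mathfrak h^\circ\times V),\qquad \Phi[\kappa,\nu,z]=\Phi(x)+\nu+\Phi_V(z),
\end{equation}
where $\Phi_V$ is the quadratic momentum map of $V$. The stabilizer of $[\kappa,\nu,z]$ is the stabilizer $\Ga_z$ of $z$. Its slice is the restriction of $V$ to $\Ga_z$, up to trivial summands.

If $W$ is connected and $\Phi$ is proper, then $\Phi(W)$ is convex, the fibers of $\Phi$ are connected, and $\Phi\colon W\to\Phi(W)$ is open~\cite{LMTW,BK}. On a compact connected manifold, a component of the momentum map therefore has exactly one critical manifold at which all normal weights are positive, namely its minimum set.

\subsection{Tubular neighborhoods and projective bundles}
Let $E=\bigoplus E_j$ be a sum of Hermitian vector bundles with connections over a symplectic manifold $Q$. Minimal coupling gives a closed $2$-form $\om_E$ on $E$, nondegenerate near the zero section, for which $\pi|z_j|^2$ generates the scalar rotation of $E_j$. If $L$ is a Hermitian line bundle and $\vartheta$ is a connection form on its unit circle bundle, then
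\begin{equation}\label{eq_coupling}
\om_{E\oplus L}=\om_E+d(\pi|\zeta|^2\vartheta),\qquad\zeta\in L.
\end{equation}
An invariant symplectic submanifold has a neighborhood equivariantly symplectomorphic to a neighborhood of the zero section in its normal bundle, with such a form.

For compact $Q$ we regard $\PP(E)$ as the symplectic quotient of $E$ at $\pi|z|^2=\ep$, with $\ep>0$ small. Its form is $\om_Q+\ep\Omega$, where $\Omega$ is closed and K\"ahler on each fiber. Such forms $\Omega$ make up a convex set. Hence, up to deformation, $\PP(E)$ does not depend on the choices, and it is unchanged if we deform $\om_Q$ or tensor $E$ with a line bundle. The manifold $\PP(E\oplus\C)$ contains a neighborhood of the zero section of $(E,\om_E)$.

\subsection{Cuts and blowups}
Let $q$ be a function whose flow is a free circle action near the hypersurface $\{q=0\}$. The \emph{cut} along $q\geq0$ is obtained by deleting $\{q<0\}$ and collapsing the orbits in $\{q=0\}$~\cite{Le}. Near the collapsed set it is the symplectic quotient of the product with $\C$ at $q-\pi|\zeta|^2=0$. Hamiltonian actions preserving $q$ descend to the cut, and cutting commutes with symplectic reduction.

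The \emph{blowup} of $X$ along a compact symplectic submanifold $B$ is the cut along $\pi|z|^2\geq\ep$ in a tubular neighborhood of $B$. Up to deformation it is independent of the choices. If $B$ has real codimension two, the blowup is a deformation of $X$, and the exceptional divisor is identified with $B$. Suppose that a torus preserves $B$ and that $S\not\subset B$ is a component of its fixed set. Then the proper transform of $S$ is the blowup of $S$ along $S\cap B$, and it is a fixed component with the same normal weights. Finally, $X\sim X'$ implies $X\times P\sim_G X'\times P$ for every $G$-manifold $P$.

\subsection{Symplectic zero sets}
The following is used only in Section~\ref{sec_models}.

\begin{theorem}[Donaldson~\cite{Do}, Auroux~\cite{Au}]\label{thm_DA}
Let $(Q,\om)$ be a compact symplectic manifold, $A$ a complex line bundle with $c_1(A)=[\om]$, and $E$ a complex vector bundle over $Q$. For all large $j$, the bundle $E\otimes A^j$ has a section transverse to zero whose zero set $B$ is a symplectic submanifold, possibly empty. The derivative of the section is an isomorphism from the symplectic normal bundle of $B$ to $(E\otimes A^j)|_B$, homotopic to a complex linear one.
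\end{theorem}

\section{From torus actions to lists of integers}\label{sec_lists}

\subsection{Cobordisms}

\begin{definition}\label{def_cob}
A \emph{cobordism} is a triple $\W=(W,K,I)$. Here $K$ is a torus, $W$ is a symplectic manifold with a Hamiltonian action of $K\times G$, and $I=[\alpha,\beta]\subset\kk^*$ is a segment with direction $\lambda=\beta-\alpha\neq0$. Let $\Phi$ be the momentum map of $K$ and $Z=\Phi^{-1}(I)$. We require:
\begin{enumerate}
\item[(C1)] $Z$ is compact, and $K$ acts freely on $\Phi^{-1}(\alpha)$ and $\Phi^{-1}(\beta)$;
\item[(C2)] at every point of $Z$ the stabilizer $\Ga\subset K$ acts faithfully on the slice $V$;
\item[(C3)] if this $\Ga$ is infinite, then $\dim\Ga=1$, the form $\lambda$ does not vanish on its Lie algebra, and the identity component $\Ga^0$ has weights of both signs on $V$.
\end{enumerate}
The \emph{ends} of $\W$ are the $G$-manifolds $\Phi^{-1}(\alpha)/K$ and $\Phi^{-1}(\beta)/K$. A point of $Z$ is \emph{singular} if its stabilizer is infinite.
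\end{definition}

We freely replace $W$ by an invariant neighborhood of $Z$. At a singular point we use the splitting $\kk^*=\mathfrak h^\circ\oplus\R\lambda$ in~\eqref{eq_model}. Then, over the interior of $I$, the set $Z$ is locally
\begin{equation}\label{eq_Z}
K\times_\Ga V\ \text{ at a singular point},\qquad K\times_\Ga(\R\lambda\times V)\ \text{ at a nonsingular point}.
\end{equation}
In particular, only finitely many stabilizers occur on $Z$. For $g\in K\setminus\{1\}$, the fixed set $Z^g$ is a compact manifold lying over the interior of $I$.

\subsection{Types and their lists}

\begin{definition}
The \emph{type} of a singular point is the pair $(\Ga,V)$, where $\Ga$ is regarded as a subgroup of $K$ and $V$ is taken up to isomorphism. Let $\chi_1,\dots,\chi_\ell$ be the characters of $\Ga$ on $V$, and let $w_1,\dots,w_\ell\in\Z$ be their restrictions to the circle $\Ga^0$. The \emph{list} of the type is $r=(r_1,\dots,r_\ell)$, where
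\[
r_i=\operatorname{sign}(w_i)\,|\ker\chi_i|\ \text{ if }w_i\neq0,\qquad r_i=0\ \text{ if }w_i=0 .
\]
It is defined up to order and overall sign. We put $\|r\|=\max_i|r_i|$.
\end{definition}

By~\eqref{eq_model} and compactness, a cobordism has finitely many types. We write $\|\W\|$ for the largest $\|r\|$ among them, and $\|\W\|=0$ if there are none.

Lists have a lattice description. At any point of $Z$, singular or not, the characters of the slice embed $\Ga$ in $(S^1)^\ell$. Write the torus $(S^1)^\ell/\Ga$ as $N_\R/N$ for a lattice $N$, and let $u_i\in N$ be the image of the $i$th basis vector of $\Z^\ell$. The $u_i$ span $N_\R$, and
\begin{equation}\label{eq_kernel}
\Ga=\Big\{a\in\R^\ell/\Z^\ell\ :\ \sum a_iu_i\in N\Big\}.
\end{equation}
At a singular point $N$ has rank $\ell-1$, and $\sum w_iu_i=0$ is the only linear relation up to scale. The group $\ker\chi_i$ is the kernel of the map $(S^1)^{\ell-1}\to N_\R/N$ given by the $u_j$ with $j\neq i$. So Cramer's rule gives, up to overall sign,
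\begin{equation}\label{eq_cramer}
r_i=(-1)^i\det(u_1,\dots,\widehat{u_i},\dots,u_\ell),
\end{equation}
and $r$ is a positive multiple of $w$.

A \emph{restriction} of $(\Ga,V)$ is a pair $(\Ga_1,V)$ with $\Ga_1\subset\Ga$ closed and of finite index, possibly $\Ga_1=\Ga$. Since $\chi_i(\Ga^0)=S^1$ when $w_i\neq0$, the list of the restriction is $r/[\Ga:\Ga_1]$. In particular, a proper restriction has strictly smaller $\|r\|$.

\begin{lemma}\label{lem_Y}
For $g\in K\setminus\{1\}$, let $Y(g)$ be the union of the components of $Z^g$ that contain a nonsingular point.
\begin{enumerate}
\item[(a)] A singular point lies in $Y(g)$ if and only if $g\in\Ga$ and $\chi_i(g)=1$ for some $i$ with $r_i\neq0$.
\item[(b)] If $Y(g)$ is not empty, it contains a singular point.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x\in Z^g$ be singular. If $\chi_i(g)=1$ and $r_i\neq0$, then the nonzero points of the $i$th axis in~\eqref{eq_Z} are nonsingular and fixed by $g$, so $x\in Y(g)$. If there is no such $i$, then $\Ga^0$ acts trivially on $Z^g$ near $x$. It then acts trivially on the whole component through $x$, and $x\notin Y(g)$.

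(b) The position of $\Phi$ along $I$ attains a maximum on $Y(g)$. By~\eqref{eq_Z} this cannot happen at a nonsingular point, because the direction $\R\lambda$ is fixed by $g$.
\end{proof}

\subsection{The cutting operation}

We identify $K$ with the subgroup $K\times\{0\}$ of $K\times S^1$.

\begin{prop}\label{prop_mod}
Let $\W=(W,K,I)$ be a cobordism, let $g\in K\setminus\{1\}$, and let $Y$ be a $G$-invariant union of components of $Z^g$. There is a cobordism $\W'=(W',K\times S^1,I')$ with the same ends, such that each type of $\W'$ is either the type of a point of $Z\setminus Y$ or a restriction of a child of the type of a singular point of $Y$.

The \emph{children} of such a type $(\Ga,V)$, with list $r$, are as follows. Write $\chi_i(g)=e^{2\pi\mathrm ic_i}$ with $0\leq c_i<1$. There is one child $(\Ga_k,V_k)$ for each $k$ with $c_k>0$, and its list $r'$ is given by
\begin{equation}\label{eq_child}
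r'_k=r_k,\qquad r'_i=c_kr_i-c_ir_k\quad(i\neq k).
\end{equation}
Moreover, $\Ga_k\cap K=\ker\chi_k$, and this subgroup acts trivially on the $k$th axis of $V_k$.
\end{prop}

We call $\W'$ the \emph{modification} of $\W$ by $g$ with \emph{center} $Y$.

\begin{proof}
\emph{Step 1: a local circle action.} Let $\widehat Y$ be an invariant open subset of the symplectic submanifold $W^g$ with $\widehat Y\cap Z=Y$. Its normal bundle is a sum of eigenbundles $E_c$, with $0<c<1$, on which $g$ acts by $e^{2\pi\mathrm ic}$. On an invariant tubular neighborhood $U$ of $\widehat Y$ put
\[
f=\pi\sum_c c\,|z_c|^2 .
\]
The flow of $f$ commutes with $K\times G$, and its time-one map is $g$. Choose $\xi\in\kk$ with $\exp\xi=g$. Then
\[
h=f-\langle\Phi,\xi\rangle
\]
generates a circle action on $U$ that commutes with $K\times G$.

Let $U_0$ be an open neighborhood of $Y$ that is invariant under all these actions, has compact closure in $U$, and misses $\Phi^{-1}(\alpha)$ and $\Phi^{-1}(\beta)$. The function $f$ is positive on the compact set $Z\cap\partial U_0$. Take $\ep>0$ so small that $f>2\ep$ there, and delete from $W$ the compact set $\partial U_0\cap\{f\leq2\ep\}$. The set $\{x\in U_0:f(x)\leq2\ep\}$ is now closed in $W$.

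\emph{Step 2: the cut.} The torus $K'=K\times S^1$ acts on $W\times T^*S^1$ with momentum map $(\Phi,s)$. Put $\sigma=s+\langle\Phi,\xi\rangle$ and consider the open set $\{0<\sigma<2\ep\}$. Over $U_0$, the function
\[
q=f-\sigma=h-s
\]
generates a circle action. This action is free because it translates $\theta$. Let $W'$ be the cut of $\{0<\sigma<2\ep\}$ along $q\geq0$, with nothing changed outside $U_0$. It is a symplectic manifold with a Hamiltonian action of $K'\times G$. Put
\[
I'=\{(\nu,\ \ep-\langle\nu,\xi\rangle):\nu\in I\}.
\]
The preimage $Z'$ of $I'$ is defined by $\Phi\in I$ and $\sigma=\ep$. It is a quotient of the product of $S^1$ with $Z\setminus\{x\in U_0:f(x)<\ep\}$, so it is compact.

Away from the collapsed set, $W'$ is open in $W\times T^*S^1$. There a point of $Z'$ has the same stabilizer and slice as its image in $Z\setminus Y$. Hence (C1) holds, the ends are unchanged, and (C2) and (C3) hold at these points.

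\emph{Step 3: the collapsed set.} Over $U_0$, the cut is the quotient of an open subset of $U_0\times T^*S^1\times\C$ at $h-s-\pi|\zeta|^2=0$. Taking the slice $\theta=0$ identifies it with an open subset of $U_0\times\C$, on which $K'$ acts with momentum map $(\Phi,\,h-\pi|\zeta|^2)$. The collapsed part of $Z'$ consists of the points $(x,0)$ with $x\in Z\cap U_0$ and $f(x)=\ep$.

Let $y\in Y$ have $K$-stabilizer $\Ga$ and slice $V$. Define $c_i$ as in the statement, and $N$ and $u_i$ as in~\eqref{eq_kernel}. Since $g\in\Ga$, the vector
\[
u=\sum c_iu_i
\]
lies in $N$. The flow of $f$ fixes $y$, so the $K'$-orbit of $(y,0)\in U_0\times\C$ is its $K$-orbit. Its $K'$-stabilizer is
\[
\widetilde\Ga=\{(\gamma\exp(t\xi),\ t\bmod1):\gamma\in\Ga,\ t\in\R\}.
\]
Its slice is $V\oplus\C$, on which the displayed element acts by
\[
z_i\mapsto\chi_i(\gamma)e^{2\pi\mathrm itc_i}z_i,\qquad\zeta\mapsto e^{-2\pi\mathrm it}\zeta .
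\]
This action is faithful. It identifies $\widetilde\Ga$ with the group~\eqref{eq_kernel} of the vectors $u_1,\dots,u_\ell,u$.

Cover $Y$ by finitely many models~\eqref{eq_model} for the $K'$-action on $U_0$, centered at points $y\in Y$. The function $f$ is the component of the momentum map along $(\xi,1)$, which lies in the Lie algebra of $\widetilde\Ga$. So in each model $f=\pi\sum c_i|z_i|^2$. For $\ep$ small, these models contain all $x\in Z\cap U_0$ with $f(x)=\ep$. Such an $x$ has $z_k\neq0$ for some $k$ with $c_k>0$.

Let $\Ga_k\subset\widetilde\Ga$ be the subgroup fixing the $k$th axis, and let $V_k$ be $V$ with the coordinate $z_k$ replaced by $\zeta$. Then $\Ga_k$ is the group~\eqref{eq_kernel} of the vectors obtained from $u_1,\dots,u_\ell$ by replacing $u_k$ with $u$. These vectors span $N_\R$ because $c_k\neq0$, so $\dim\Ga_k=\dim\Ga$.

The stabilizer of $(x,0)$ is contained in $\Ga_k$, and its slice is $V\oplus\C$ up to trivial summands. This proves (C2). It also shows that if $(x,0)$ is singular, then $y$ is singular and the type of $(x,0)$ is a restriction of $(\Ga_k,V_k)$. Formula~\eqref{eq_child} follows from~\eqref{eq_cramer} by expanding the determinants linearly in $u$. The statement about $\Ga_k\cap K$ follows by setting $t=0$.

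\emph{Step 4: condition (C3).} Let $y$ be singular. The Lie algebra of $\Ga_k$ is spanned by a vector $(\eta+t\xi,t)$ with $\eta$ in the Lie algebra of $\Ga$. We have $\eta\neq0$, since otherwise $tc_k=0$. The direction of $I'$ is $(\lambda,-\langle\lambda,\xi\rangle)$, and its value on this vector is $\langle\lambda,\eta\rangle\neq0$.

Finally, suppose that $r'$ did not have entries of both signs. Substituting $u=\sum c_iu_i$ into the linear relation with coefficients $r'$ would give a nontrivial relation among the $u_i$ with coefficients of one sign. This contradicts (C3) for $\W$.
\end{proof}

\section{Standard form of the lists}\label{sec_standard}

In all the modifications below, whether a singular point lies on the center depends only on its type. A modification therefore removes the types on the center, introduces at most the restrictions of their children, and changes no other type. Two types are \emph{similar} if they have the same circle $\Ga^0$ and the same weights for this circle. Similar types have proportional lists.

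\begin{lemma}\label{lem_elem}
Choose a type of $\W$ and a sign for its list. There is a modification whose center is the set of points of similar type, such that the children of each similar type, with list $r$, are as follows.
\begin{enumerate}
\item[$(+)$] For each $k$ with $r_k>0$: the entry $r_k$ is kept, every other positive entry $r_i$ becomes $r_i-r_k$, and the remaining entries are kept.
\item[$(-)$] For each $k$ with $r_k<0$: the entry $r_k$ is kept, every positive entry becomes $|r_k|$, and the remaining entries become $0$.
\end{enumerate}
\end{lemma}

We call this an \emph{elementary modification}. It does not increase $\|\W\|$.

\begin{proof}
Let $\eta$ be the generator of the circle $C=\Ga^0$ whose weights $w_i$ have the chosen signs. Take $g=\exp(-t\eta)$, where $t>0$ is so small that $t|w_i|<1$ for all $i$ and every stabilizer on $Z$ containing $g$ contains $C$. Then $Z^g=Z^C$, and the points of similar type form a $G$-invariant union of its components.

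Put $\delta_i=1$ if $r_i>0$ and $\delta_i=0$ otherwise. Then $c_i=\delta_i-tw_i$, which is positive exactly when $r_i\neq0$. Since $w$ is proportional to $r$, formula~\eqref{eq_child} becomes $r'_i=\delta_kr_i-\delta_ir_k$ for $i\neq k$.
\end{proof}

\begin{definition}
A list $r$, or a type with this list, is \emph{standard} if some entry of absolute value $\|r\|$ is the only entry of its sign. The position of such an entry is an \emph{apex}.
\end{definition}

\begin{lemma}\label{lem_standard}
Finitely many elementary modifications, centered at nonstandard types, make all types of $\W$ standard. Let $m\geq\|\W\|$. If every nonstandard list of $\W$ has at most one entry of absolute value $m$, then so does every list created in the process. The same holds with ``at most one'' replaced by ``no''.
\end{lemma}

\begin{proof}
Define the \emph{size} of $r$ to be $2\|r\|+1$ if both $\|r\|$ and $-\|r\|$ are entries, and $2\|r\|$ otherwise. Take a nonstandard type of largest size, choose the sign so that $+\|r\|$ is an entry, and apply Lemma~\ref{lem_elem}.

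Let $r$ be the list of any type on the center. The children $(-)$ are standard, and so are the children $(+)$ with $r_k=\|r\|$. In a child $(+)$ with $r_k<\|r\|$, all positive entries are less than $\|r\|$, and $-\|r\|$ occurs only if it occurred in $r$. Such a child has smaller size. Restrictions preserve standardness and do not increase size. So the number of nonstandard types of the largest size drops, and the process ends.

For the last statements, suppose that $+m$ is the only entry of $r$ of absolute value $m$. The child $(+)$ with $r_k=m$ has exactly one such entry, and the other children have none. If $\|r\|<m$, no child has one.
\end{proof}

\begin{prop}\label{prop_reduce}
Every cobordism has the same ends as a cobordism in which all types are standard and $\|\W\|\leq1$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem_standard} we may assume that all types are standard. Let $m=\|\W\|\geq2$, and call a type \emph{heavy} if $\|r\|=m$. Up to order and sign, a standard heavy list is
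\[
(m,-b_1,\dots,-b_l,0,\dots,0),\qquad l\geq1,\quad 1\leq b_i\leq m .
\]
We divide the standard heavy types into three classes:
\begin{enumerate}
\item $l\geq2$ and some $b_i=m$;
\item $l=1$ and $b_1=m$;
\item all $b_i<m$.
\end{enumerate}
Let $n_j$ be the number of types in class $j$. We show how to decrease $(n_1,n_2,n_3)$ lexicographically, while keeping all types standard and $\|\W\|\leq m$. Repeating this removes all heavy types, and induction on $m$ finishes the proof. A proper restriction of a child is never heavy, so only the children themselves need to be counted.

Let $j$ be the first nonempty class, and let $\tau=(\Ga,V)$ be a type in it, with apex $p$. The group $\ker\chi_p$ has order $m\geq2$. Choose $g\neq1$ in it. We continue to regard $g$ as an element of the larger tori that appear below.

\emph{Step 1.} For each similarity class of types of $\W$ with at least three nonzero entries, in turn, perform the elementary modification, choosing the sign so that the apex is positive. Each of these types has a single child $(+)$, which has the same list and the same apex. Each child $(-)$ has just two nonzero entries, $b_i$ and $-b_i$. So all types remain standard.

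The circle of a child acts nontrivially on its $k$th axis. By the last statement of Proposition~\ref{prop_mod}, it is therefore not contained in the original torus, and the child is not affected by the later modifications of this step. The same statement gives the following at the end of the step.
\begin{enumerate}
\item[$(*)$] If a type has at least three nonzero entries and its stabilizer contains $g$, then $g$ fixes the axis of its apex.
\end{enumerate}

Define the \emph{successor} of a type of $\W$ to be its child $(+)$ if it was modified, and the type itself otherwise. A child $(-)$ is heavy only if its parent is in class 1, and then it is in class 2. So the classes before $j$ are still empty, and every type of class $j$ is the successor of an original type of class $j$. By Proposition~\ref{prop_mod}, the stabilizer of the successor $\tau'$ of $\tau$ contains $g$, and $g$ fixes the axis of its apex.

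\emph{Step 2.} Perform the modification by $g$ with center $Y(g)$; if $Y(g)$ is empty, do nothing. By Lemma~\ref{lem_Y}(a), whether a singular point lies on this center depends only on its type, and all points of type $\tau'$ lie on it. So $\tau'$ is absent after this step.

Consider a type on the center. We claim that its entries $r_i$ with $c_i>0$ are all nonnegative or all nonpositive. If there are at least three nonzero entries, this follows from $(*)$. If there are two, then $c_i=0$ for one of them by Lemma~\ref{lem_Y}(a).

By the claim, the terms $c_kr_i$ and $c_ir_k$ in~\eqref{eq_child} never have opposite signs. Hence
\[
|r'_i|\leq\max(c_k|r_i|,\ c_i|r_k|)<m\qquad(i\neq k).
\]
Thus a child has at most one entry of absolute value $m$, and it has one only if $|r_k|=m$.

In particular, a type of class 3 has at most one heavy child, obtained by taking $k$ to be the position of the entry $m$. The other entries of this child are $c_kr_i-c_im\leq0$, so it is standard and of class 3. If $j=3$, then $\tau'$ has no heavy child, because $c_k=0$ at its apex.

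\emph{Step 3.} Apply Lemma~\ref{lem_standard}.

Steps 2 and 3 create only lists with at most one entry of absolute value $m$, so they create no type of class 1 or 2. If $j\leq2$, the earlier classes are therefore still empty and $n_j$ has dropped. If $j=3$, no heavy type is nonstandard after Step 2, so Step 3 creates no heavy type. Each successor of class 3 then accounts for at most one final heavy type, and $\tau'$ accounts for none. So $n_3$ has dropped, while $n_1=n_2=0$.
\end{proof}

\section{Wall crossing and the factorization theorem}\label{sec_walls}

The next proposition is the wall-crossing argument of Guillemin and Sternberg~\cite{GS89}. We include the proof because we need it equivariantly, and with several different circles on one level.

\begin{prop}\label{prop_wall}
If all types of $\W$ are standard and $\|\W\|\leq1$, then the ends of $\W$ are equivalent under $\sim_G$.
\end{prop}

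\begin{proof}
By Lemma~\ref{lem_Y}, the set $Y(g)$ is empty for every $g\neq1$. So nonsingular points have trivial stabilizer. At a singular point, the character of an apex is an isomorphism from $\Ga$ to a circle. For a suitable generator $\eta$ of this circle, the weights are $(-1,1,\dots,1,0,\dots,0)$, with at least one entry $+1$.

The function $\langle\Phi,\eta\rangle$ is locally constant on $W^\Ga$, and $\langle\lambda,\eta\rangle\neq0$. Hence the singular points lie over finitely many points of $I$. Between these points the quotients $W_\nu=\Phi^{-1}(\nu)/K$ form a smooth family of $G$-manifolds, which is a deformation by Ehresmann's theorem.

Let $\nu_0\in I$ be a singular value, and let $S$ be the set of singular points of one type over $\nu_0$. Then $S$ is compact, and $S=\widehat S\cap Z$ for a small invariant open subset $\widehat S$ of $W^\Ga$ on which the stabilizer is exactly $\Ga$. The normal bundle of $\widehat S$ is $E\oplus L$, where $\Ga$ has weight $1$ on $E$ and weight $-1$ on the line bundle $L$. Near $S$ we identify $W$ with $E\oplus L$, with the form~\eqref{eq_coupling}.

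Let $P$ be the unit circle bundle of $L$, and consider
\[
\widehat U=(E\times_{\widehat S}P)\times\R,\qquad\widehat\om=\om_E+d(s\vartheta),
\]
where $s$ is the coordinate on $\R$. Near $\{z=0,\ s=0\}$ the form $\widehat\om$ is symplectic, and $E\oplus L$ is the cut of $\widehat U$ along $s\geq0$. The action of $K\times G$ and its momentum map extend from $\{s>0\}$ to $\widehat U$. The torus $K$ acts freely on $P$, and hence on $\widehat U$. On the level $\nu$ of the extended momentum map we have
\[
s=\pi|z|^2-a(\nu),\qquad a(\nu)=\langle\nu-\nu_0,\eta\rangle .
\]

Fix a small $R>0$ and take $\nu\in I$ close to $\nu_0$, with $|a(\nu)|<R/2$. The part $\pi|z|^2\leq R$ of this level is compact, since it is close to $P|_S$. On its subset $\pi|z|^2>R/2$ we have $s>0$, so there it agrees with the level $\nu$ of $W$. We may therefore replace the part $\{\pi|z|^2<R\}$ of $W_\nu$ near $S$ by the corresponding part of the quotient of $\widehat U$.

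Do this for each of the finitely many disjoint sets $S$ over $\nu_0$. We obtain $G$-manifolds $X_\nu$. They form a smooth family across $\nu_0$, because $K$ acts freely on all the pieces.

On $X_\nu$ the function $\pi|z|^2$ generates the scalar rotation around the compact symplectic submanifold $B_\nu=\{z=0\}$. Cutting commutes with reduction, so near $S$ the space $W_\nu$ is the cut of $X_\nu$ along $\pi|z|^2\geq a(\nu)$. This cut changes nothing if $a(\nu)<0$, and it is the blowup along $B_\nu$ if $a(\nu)>0$. Hence $W_\nu\sim_G X_\nu\sim_G X_{\nu_0}$ for $\nu$ on either side of $\nu_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_fact}]
Since $\Phi$ is proper, the values with nonempty free level set form an open set. Moving $\alpha$ and $\beta$ slightly only deforms the two quotients. Over a compact neighborhood of $[\alpha,\beta]$, finitely many stabilizer algebras $\mathfrak h$ occur, and the points with a given $\mathfrak h$ are mapped into finitely many translates of $\mathfrak h^\circ$. We may therefore assume that $\alpha\neq\beta$, that $I=[\alpha,\beta]$ misses the translates of codimension at least two, and that $I$ is not parallel to those of codimension one.

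We check that $(W,K,I)$ is a cobordism. Condition (C1) is clear. If an element of a stabilizer acts trivially on the slice, then by~\eqref{eq_model} it acts trivially on an open set, and hence on $W$. Since the action is free somewhere, this proves (C2). By convexity, $I$ lies in the interior of $\Phi(W)$. If the weights at a singular point had only one sign, then~\eqref{eq_model} would contradict the openness of $\Phi$ onto its image. This proves (C3).

The theorem now follows from Propositions~\ref{prop_reduce} and~\ref{prop_wall}.
\end{proof}

\section{Minimal models for torus actions}\label{sec_models}

We first show that the class of a manifold is determined by a neighborhood of its minimum.

\begin{prop}\label{prop_min}
Let $M$ be a connected $(S^1\times G)$-manifold on which the circle acts nontrivially. Let $F$ be the minimum set of the momentum map $\mu$ of the circle, and let $E$ be its normal bundle. Then $M\sim_G\PP(E\oplus\C)$.
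\end{prop}

\begin{proof}
We may assume that the circle acts effectively. Suppose first that $E$ has rank one. Then its weight is $1$. Normalize $\min\mu=0$, and apply Theorem~\ref{thm_fact} to $M\times\C$ with the proper momentum map $\mu+\pi|\zeta|^2$. The circle acts freely on all large levels and on all small positive levels. The corresponding quotients are $M$ and $\PP(E\oplus\C)$.

In general, the manifolds $M_1=M$ and $M_2=\PP(E\oplus\C)$ have isomorphic neighborhoods of their minimum sets. Suppose that $E$ has rank at least two. Let $a$ be its least weight and $E_a$ the corresponding summand. Make the same small equivariant blowup along $F$ in both manifolds. The new minimum set is $\PP(E_a)$, and its normal weights are $a$ and the differences $b-a$, for the weights $b>a$ of $E$. The new minimum sets again have isomorphic neighborhoods, and the sum of the normal weights has decreased.

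After finitely many steps the normal bundle has rank one. By the first paragraph, the blowups of $M_1$ and $M_2$ are then equivalent to the same projective bundle.
\end{proof}

In the next two statements, $Q$ is a compact connected symplectic manifold on which the torus $T$ acts trivially, and $T$ acts linearly on the fibers of the bundles over $Q$. The case of trivial $T$ is included.

\begin{lemma}\label{lem_twist}
Let $E=E'\oplus E''$ be an invariant splitting of a complex vector bundle over $Q$, with $E'\neq0$. Let $b\colon\widetilde Q\to Q$ be the blowup along a compact symplectic submanifold $B$, with exceptional divisor $D$. Then
\[
\PP(E)\ \sim_T\ \PP\big((b^*E'\otimes\OO(-D))\oplus b^*E''\big).
\]
\end{lemma}

\begin{proof}
Let the circle act on $\PP(E\oplus\C)$ by scalar multiplication on $E$. The minimum set is $Q$, and the maximum set is the hypersurface $\PP(E)$. When the fibers are small, $\PP(E''\oplus\C)|_B$ is an invariant symplectic submanifold. Blow it up.

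The new minimum set is the proper transform $\widetilde Q$ of $Q$. Along $B$, the summand $E'$ is normal to the center and $E''$ is tangent to it. So the normal bundle of $\widetilde Q$ is $(b^*E'\otimes\OO(-D))\oplus b^*E''$, with all weights equal to $1$. The new maximum set is a hypersurface, namely the blowup of $\PP(E)$ along $\PP(E'')|_B$.

The circle acts freely on the levels near the minimum and near the maximum. The two quotients are the right-hand side of the statement and a deformation of the new maximum set. Now apply Theorem~\ref{thm_fact}.
\end{proof}

\begin{prop}\label{prop_bundle}
If $E\neq0$ is a complex vector bundle over $Q$ whose fiber is the $T$-representation $V$, then $\PP(E)\sim_T Q\times\PP(V)$.
\end{prop}

\begin{proof}
We may assume $\dim Q>0$. Before each use of Theorem~\ref{thm_DA}, we deform and rescale the form on the base so that its class is integral. This changes $\PP(E)$ by a deformation.

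Write $E$ as a sum of bundles on each of which $T$ acts by a single character. Suppose that a summand $E_1$ has rank at least two. Take a section of $E_1\otimes A^j$ as in Theorem~\ref{thm_DA}, with zero set $B$. After a homotopy, the section is complex linear on the fibers of a tubular neighborhood of $B$. The line that it spans then extends over the blowup $\widetilde Q$ along $B$, so $b^*E_1$ splits off a line bundle.

Lemma~\ref{lem_twist}, with $E''=0$, gives $\PP(E)\sim_T\PP(b^*E)$. By repeating this step we may assume that $E$ is a sum of invariant line bundles $L_i$ over a manifold $Q'\sim Q$.

For large $j$, Theorem~\ref{thm_DA} gives symplectic hypersurfaces $D_0$ and $D_1$ in $Q'$ with $\OO(D_0)\cong A^j$ and $\OO(D_1)\cong L_i\otimes A^j$. Blowing up a hypersurface only deforms the base. So Lemma~\ref{lem_twist} lets us replace $L_i$ by $L_i\otimes\OO(-D_1)\cong\OO(-D_0)$, without changing the character of $T$. The same lemma, read backwards, replaces $\OO(-D_0)$ by the trivial bundle. Doing this for every $i$ gives $\PP(E)\sim_T Q'\times\PP(V)\sim_T Q\times\PP(V)$.
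\end{proof}

The following lemma is the symplectic form of toric weak factorization~\cite{Mo,W97}.

\begin{lemma}\label{lem_toric}
Any two compact connected symplectic toric manifolds for the same torus are equivariantly birational.
\end{lemma}

\begin{proof}
Let $T$ be the torus, and let $v_1,\dots,v_l$ be all the primitive inward normals of the two momentum polytopes. They generate the lattice of $T$, so the kernel $K$ of the induced map $(S^1)^l\to T$ is a torus, and $(S^1)^l\cong K\times T$. The $v_i$ satisfy a linear relation with positive coefficients, so the momentum map of $K$ on $\C^l$ is proper.

Describe each polytope by inequalities with normals $v_1,\dots,v_l$, choosing the redundant inequalities to hold strictly. Delzant's construction~\cite{De} then presents both manifolds as free quotients of $\C^l$ by $K$. Apply Theorem~\ref{thm_fact}.
\end{proof}

In particular, $\CP^a\times\CP^b\sim\CP^{a+b}$.

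\begin{proof}[Proof of Theorem~\ref{thm_models}]
(a) Let $E$ be the normal bundle of $F$, with fiber $V$. All its weights are positive on $\xi_0$, and hence on a nearby rational direction. So $F$ is the minimum set for some circle in $T$. Propositions~\ref{prop_min} and~\ref{prop_bundle} give
\[
M\ \sim_T\ \PP(E\oplus\C)\ \sim_T\ F\times\PP(V\oplus\C).
\]
The representation $V$ is faithful and has dimension $n-e$. So $T$ is a subtorus of the diagonal torus of $V$, and we can write the latter as $T'\times T$ with $\dim T'=d-e$. By Lemma~\ref{lem_toric}, $\PP(V\oplus\C)$ is $(T'\times T)$-equivariantly birational to $\CP^{d-e}\times\CP^{n-d}$, where $T'$ acts on the first factor and $T$ on the second. This proves (a).

(b) If $Q(M)\sim Q(M')$, then $M\sim_T M'$ by (a). For the converse we show that the birational class of $Q(M)$ is preserved by each step. Recall that $F$ is the only fixed component whose normal weights are all positive on $\xi_0$. A deformation does not change the weights, so it only deforms $F$.

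Consider a small equivariant blowup along $B$. If $F\not\subset B$, the new minimum set is the blowup of $F$ along $F\cap B$, and $Q(M)$ changes by a blowup.

If $F\subset B$, let $a$ be the weight of the normal bundle of $B$ along $F$ that is least on $\xi_0$. Let $E_a\to F$ be the corresponding summand, of rank $j+1$. Then $F'=\PP(E_a)$ is a fixed component of the blowup. Its normal weights are the normal weights of $F$ in $B$, the weight $a$, and the differences $b-a$ for the other weights $b$ normal to $B$. These are all positive on $\xi_0$, so $F'$ is the new minimum set. By Proposition~\ref{prop_bundle} and Lemma~\ref{lem_toric},
\[
F'\times\CP^{d-e-j}\ \sim\ F\times\CP^j\times\CP^{d-e-j}\ \sim\ Q(M).
\]
This proves (b).

Finally, $Q(X\times\CP^{n-d})=X$ for every compact connected symplectic $2d$-manifold $X$ with trivial action, and for every choice of $\xi_0$. Together with (a) and (b), this gives the bijection and the independence of $\xi_0$.
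\end{proof}

\section{Examples}\label{sec_ex}

\subsection{A representative example of Proposition~\ref{prop_reduce}}
Consider an isolated fixed point of a circle action on a $6$-manifold, with weights $(2,1,-1)$. Crossing its level is a weighted blowup, and it creates a point with stabilizer $\Z/2$ in the quotient. The list $(2,1,-1)$ is not standard. Its children under Lemma~\ref{lem_elem} are
\[
(2,-1,-1),\qquad(1,1,-1),\qquad(1,1,-1).
\]
The last two describe ordinary blowups. The first has class 3 and describes the contraction of a sphere of self-intersection $-2$.

Step 1 of Proposition~\ref{prop_reduce} reproduces this list and adds $(1,-1,0)$ and $(1,0,-1)$. In Step 2 the element $g$ has order two and $c=(0,\frac12,\frac12)$, so~\eqref{eq_child} replaces $(2,-1,-1)$ by $(1,-1,0)$ and $(1,0,-1)$. These lists describe deformations. Thus the weighted blowup has been replaced by two ordinary ones. The center $Y(g)$ follows the $\Z/2$ stratum to its other end, where the same modification acts on another list.

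\subsection{Coupled angular momenta}
The coupled angular momenta system studied in~\cite{KPP} lives on $S^2\times S^2$, and its circle acts by simultaneous rotation. The minimum is a point, so $Q(M)=\CP^1$, and the model is $\CP^1\times\CP^1$ with the circle rotating one factor. By Corollary~\ref{cor_semitoric}, the same model serves for all the minimal semitoric manifolds of~\cite{KPP}.

\subsection{A non-K\"ahler example}
Tolman~\cite{To} constructed a compact $6$-manifold with a Hamiltonian action of a $2$-torus that has isolated fixed points and admits no invariant K\"ahler structure. For this manifold $Q(M)=\CP^1$. By Theorem~\ref{thm_models} it is equivariantly birational to $\CP^3$. In particular, the existence of an invariant K\"ahler structure is not preserved by $\sim_T$.

\section{Proofs of the corollaries}\label{sec_cor}

\begin{proof}[Proof of Corollary~\ref{cor_rational}]
Divide the circle by the kernel of the action and apply Theorem~\ref{thm_models}(a), with $d=n-1$. This gives $M\sim F\times\CP^{n-1-e}\times\CP^1$. Now use Lemma~\ref{lem_toric}.
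\end{proof}

\begin{remark}
Hu, Li and Ruan~\cite{HLR} proved that symplectic uniruledness is a birational invariant. Since a product with $\CP^1$ is uniruled, Theorem~\ref{thm_models} also recovers McDuff's theorem~\cite{Mc} that compact Hamiltonian circle manifolds are uniruled.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor_semitoric}]
Two compact connected symplectic surfaces are birational exactly when they have the same genus. So the first statement is Theorem~\ref{thm_models} with $d=1$.

For a compact semitoric manifold, Sepe and Tolman~\cite{ST} proved that every reduced space $\Phi^{-1}(\nu)/T$ is simply connected. The manifold $F$ is the reduced space over a vertex of the momentum polytope, so it is a point or a sphere. In both cases $Q(M)$ is a sphere. The same is true for an effective linear action of $T$ on $\CP^n$, whose fixed components are projective spaces. The result follows from Theorem~\ref{thm_models}(b).
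\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_fano}]
Lindsay and Panov~\cite{LP} proved that the minimum set $F$ of such an action is a point, a sphere, or diffeomorphic to a del Pezzo surface. A symplectic $4$-manifold diffeomorphic to a del Pezzo surface is a symplectic blowup of $\CP^2$ or of a sphere bundle over a sphere, with a standard form; see~\cite{Liu} and~\cite[Chapter 13]{MS}. Those manifolds are toric. So $F$ is rational in every case, by Lemma~\ref{lem_toric}, and Corollary~\ref{cor_rational} gives $M\sim\CP^e\times\CP^{3-e}\sim\CP^3$.
\end{proof}

\end{document}
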